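\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\op}{\operatorname}
\newcommand{\SU}{\op{SU}}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\SO}{\op{SO}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\End}{\op{End}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\codim}{\op{codim}}
\newcommand{\vol}{\op{vol}}
\newcommand{\fr}{\mathfrak}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}

\begin{document}
\title{Intersection numbers and monodromy on compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
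We exhibit non-zero Schubert classes on compact Shimura varieties of
unitary and quaternionic type which vanish on every covering of infinite
degree. Their codimension is asymptotically three quarters of the
dimension. We deduce that Hodge generic subvarieties of at least this
dimension have arithmetic monodromy.
\end{abstract}

\section{Introduction}
\label{sec:intro}
Two basic invariants of a family of abelian varieties are its
intersection numbers with the Chern classes of the Hodge bundle and its
monodromy group. Both have mostly been studied through degenerations.
Erdenberger, Grushevsky and Hulek \cite{egh} compute intersection numbers
on toroidal compactifications of $\calA_g$ by descending through the
boundary strata. They find that most of the numbers in their range are
zero, and they suggest looking for vanishing on other arithmetic
quotients as well. Concerning monodromy, Griffiths and Schmid \cite{gs}
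asked whether it is always an arithmetic group. The examples of
Deligne--Mostow \cite{dm}, Nori \cite{no2} and Brav--Thomas \cite{bt} show
that it is not, and the problem has become that of finding geometric
conditions which force arithmeticity, see \cite{sa}. The positive results
of A'Campo \cite{ac}, Beauville \cite{be} and Venkataramana \cite{v2} all
rest on unipotent elements.

On a compact Shimura variety there are no degenerations, and the lattice
has no unipotent elements. Such varieties are nevertheless central to the
geometry of $\calA_g$: Grushevsky, Mondello, Salvati Manni and Tsimerman
\cite{gmst} have shown that for large even $g$ they are its compact
subvarieties of maximal dimension. The purpose of this paper is to prove
a vanishing theorem for intersection numbers in the compact case, and to
use it to determine monodromy groups.

Let $X=\Gamma\backslash D$ be the projective manifold attached to an
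anisotropic hermitian or skew-hermitian space $W$ over a division
algebra, with non-compact real factors $\SU(p,q)$, $\Sp(2n,\RR)$ or
$\SO^*(2n)$. The definitions are recalled in Section \ref{sec:setup}. A
subspace $T\subset W$ determines a subdomain $D_T\subset D$ and an
invariant form $\eta_T$ of degree $2\codim D_T$. Under Hirzebruch
proportionality $\eta_T$ corresponds, up to a factor, to the Schubert
variety $\check D_T$ in the compact dual $\check D$. We call $T$
{\it admissible} if
\begin{itemize}
\item[(a)] $\dim D_T<\dim D_{T^\perp}$, and
\item[(b)] $T^\perp$ has Witt index at least $3$ at some real place.
\end{itemize}
Our main result is the following.

\begin{thm}\label{main}
Let $T$ be admissible and let $\Lambda\subset\Gamma$ be any subgroup. The
class of $\eta_T$ in $H^*(\Lambda\backslash D,\RR)$ is zero if and only
if $\Lambda$ has infinite index in $\Gamma$.
\end{thm}

For the volume form, which is the case $T=0$, this is obvious. The point
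is that the degree can be lowered by a fixed proportion. Let $c(X)$ be
the largest value of $\dim D_T$ for admissible $T$. If the only
non-compact factor is $\SU(p,q)$ with $p,q\ge5$, then
\begin{equation}\label{model}
 \dim X=pq\qquad{\rm and}\qquad
 c(X)\ge\left\lfloor\frac{p-1}{2}\right\rfloor
 \left\lfloor\frac q2\right\rfloor .
\end{equation}
In the other cases $c(X)$ is likewise about $\frac14\dim X$, see Section
\ref{sec:examples}.

A first consequence is that the Lefschetz theorem for fundamental groups
depends, up to finite index, only on a homology class. Let $L$ be the
class of an invariant K\"ahler form, for example the canonical class.

\begin{cor}\label{homlef}
Let $f:M\to X$ be a continuous map from a closed connected oriented
manifold, such that $f_*[M]$ is dual to a non-zero multiple of $L^c$ with
$c\le c(X)$. Then $f_*\pi_1(M)$ has finite index in $\Gamma$.
\end{cor}

For algebraic subvarieties no assumption on the class is needed. Recall
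that $V\subset X$ is {\it Hodge generic} if it lies in no special
subvariety other than $X$.

\begin{thm}\label{mono}
Let $V\subset X$ be an irreducible Hodge generic subvariety of
codimension at most $c(X)$. For every dominant morphism $S\to V$ from a
smooth connected variety, the image of $\pi_1(S)$ has finite index in
$\Gamma$. In particular the preimage of $V$ in $D$ has finitely many
irreducible components.
\end{thm}

Thus the question of Griffiths and Schmid has a positive answer for these
families, whatever the singularities of $V$. This should be compared with
the weak Lefschetz theorems of Nori \cite{no1} and Napier--Ramachandran
\cite{nr}, which require a positive normal bundle. Vanishing of homology
near the top degree for discrete groups has been obtained by methods of
Riemannian geometry, see Connell--McReynolds--Wang \cite{cmw}. Theorem
\ref{main} concerns particular classes only, but it reaches degrees whose
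distance from the top is quadratic in the rank. We do not know whether
the constant $\frac14$ is optimal, and we have not been able to answer

\begin{qu}\label{question}
Does Theorem \ref{main} remain true without condition {\rm (a)}?
\end{qu}

The proof has two parts. In Section \ref{sec:products} we intersect a
cycle with the product attached to $W=T^\perp\oplus T$, and use the
normal subgroup theorem of Margulis to find a smaller arithmetic group
inside $\Lambda$. The idea of cutting with product loci comes from
\cite{gmst}, and the averaging over Hecke translates is due to
Venkataramana \cite{v1}. In Sections \ref{sec:orbits} and
\ref{sec:generation} we enlarge this arithmetic group one dimension at a
time, by means of Ratner's theorem. What is needed there is a case of a
question of Nori, which was studied by Chatterji--Venkataramana \cite{cv}
and has a negative answer in general \cite{dgk}. Finally, Theorem
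\ref{mono} uses the Ax--Schanuel theorem \cite{mpt} in the manner of
\cite{es}, \cite{ku} and \cite{gmst}.

\smallskip
All varieties are complex, and dimensions of varieties and domains are
complex dimensions.

\section{The varieties and the classes $\eta_T$}
\label{sec:setup}
Let $F$ be a totally real number field and $B$ a division algebra with
involution over $F$. Let $W$ be a right $B$-vector space of dimension $n$
with a form $h$, and put $G=\op{Res}_{F/\QQ}\SU(W,h)$, so that
$G(\RR)=\prod_\sigma G_\sigma$ where $\sigma$ runs through the real
places of $F$. We consider three cases.
\begin{itemize}
\item[(A)] $B$ has degree $\delta$ over its centre, which is a CM
extension of $F$. The involution is of the second kind and $h$ is
hermitian. Then $G_\sigma=\SU(p_\sigma,q_\sigma)$ with
$p_\sigma+q_\sigma=n\delta$.
\item[(C)] $B$ is a quaternion algebra over $F$ with its canonical
involution, $h$ is hermitian, and each $G_\sigma$ is compact or
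$\Sp(2n,\RR)$.
\item[(D)] $B$ is as in (C), $h$ is skew-hermitian, and each $G_\sigma$
is compact or $\SO^*(2n)$, the latter occurring where $B$ ramifies.
\end{itemize}
We assume that $G(\RR)$ is not compact and that $h$ is anisotropic. The
second condition is automatic if some $G_\sigma$ is compact. Let
$D=\prod D_\sigma$ be the bounded symmetric domain of $G$, let
$\Gamma\subset G(\QQ)$ be a neat arithmetic subgroup, and put
$X=\Gamma\backslash D$. We do not assume that $\Gamma$ is a congruence
subgroup. Little is lost by thinking only of case (A) with $\delta=1$.

The words subspace, line and plane always refer to $B$-subspaces of $W$.
Each subspace $E$ is non-degenerate. We write $G_E\subset G$ for its
special unitary group, acting trivially on $E^\perp$, and $\fr g_E$ for
the corresponding Lie algebra over $F$. We also put
$\Gamma_E=\Gamma\cap G_E$ and $X_E=\Gamma_E\backslash D_E$, where $D_E$ is
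the domain of $G_E$. There is a natural holomorphic embedding
$D_E\times D_{E^\perp}\subset D$.

We use the following standard facts, see \cite{pr}. The group $G_E(\RR)$
is connected, $G_E(\QQ)$ is dense in it and has no non-trivial unipotent
elements, and $\Gamma_E$ is cocompact. If $\dim E\ge3$, then $\fr g_E$ is
absolutely simple and acts irreducibly on $E$. If moreover $G_E(\RR)$ is
not compact, then its arithmetic subgroups are Zariski dense.
Irreducibility has the following consequence for $\dim E\ge3$:
\begin{equation}\label{irred}
 \text{if $G_E$ preserves a subspace $E'$, then $E\subset E'$ or
 $E\perp E'$.}
\end{equation}
Indeed, $\fr g_EE'$ spans an invariant subspace of $E\cap E'$, which is
zero only if $E'\subset E^\perp$.

We write $E_\sigma=E\otimes_{F,\sigma}\RR$ and
$E_\RR=\bigoplus E_\sigma$, and similarly for algebras. At a non-compact
place $B_\sigma$ is $M_\delta(\CC)$, $M_2(\RR)$ or $\HH$. By Morita
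equivalence the submodules of $W_\sigma$ correspond to the subspaces of
the standard representation $\CC^{n\delta}$, $\RR^{2n}$ or $\HH^n$ of
$G_\sigma$. The {\it Witt index} $r_\sigma(E)$ is the largest rank of a
totally isotropic free $B_\sigma$-submodule of $E_\sigma$. For signature
$(a,b)$ in case (A) it equals $\lfloor\min(a,b)/\delta\rfloor$, and at a
non-compact place in cases (C) and (D) it equals
$\lfloor\frac12\dim E\rfloor$. It drops by at most $k$ on passing to the
orthogonal complement of a non-degenerate free submodule of rank $k$.

We now define $\eta_T$. Fix an invariant K\"ahler metric on $D$ and a
point $o\in D_{T^\perp}\times D_T$, with stabilizer $K\subset G(\RR)$.
Let $\fr p$ be the tangent space of $D$ at $o$ and let
$\fr t\subset\fr p$ be the tangent space of the factor $D_T$. Denote by
$\nu$ the pullback to $\fr p$ of the volume form of $\fr p/\fr t$. Then
$\eta_T$ is the $G(\RR)$-invariant form with
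\begin{equation}\label{defeta}
 \eta_T(o)=\int_Kk^*\nu\,dk ,
\end{equation}
where $dk$ has total mass one. Like all invariant forms it is harmonic.
For an invariant form $\alpha$ of degree $2\dim D_T$ we have
\begin{equation}\label{pairing}
 \alpha\wedge\eta_T=\alpha(\fr t)\vol_D ,
\end{equation}
where $\alpha(\fr t)$ is the value on an oriented orthonormal real basis
of $\fr t$. This property characterizes $\eta_T$ among invariant forms,
and it shows that
\begin{equation}\label{positive}
 \langle \eta_T\,L^{\dim D_T}\rangle_X>0 .
\end{equation}

The following lemma is the easy case of Theorem \ref{main}.

\begin{lm}\label{reducible}
Let $T$ satisfy {\rm (b)}. If a subgroup of finite index of
$\Lambda\subset\Gamma$ preserves a subspace $E\ne0,W$, then $\eta_T$ is
exact on $\Lambda\backslash D$.
\end{lm}
\begin{proof}
The reduced norm on $E$ takes only roots of unity as values on the
stabilizer of $E$ in $\Gamma$. Hence a subgroup $\Lambda'$ of finite index
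of $\Lambda$ lies in $\Gamma_E\times\Gamma_{E^\perp}$. The cohomology of
$\Lambda\backslash D$ injects into that of $\Lambda'\backslash D$, which
is homotopy equivalent to $\Lambda'\backslash(D_E\times D_{E^\perp})$. So
it is enough to show that $\eta_T$ restricts to the zero form on
$D_E\times D_{E^\perp}$.

Fix a point $z=go$ of this product, with stabilizer $K_z$. Up to a
constant, $\nu$ is the wedge of a basis of the conormal space of $\fr t$
with its conjugate. By (\ref{defeta}) it thus suffices to find, for a
dense set of $k\in K_z$, a non-zero covector which is conormal both to
$kg\fr t$ and to $D_E\times D_{E^\perp}$.

Let $\sigma$ be as in (b). The cotangent space of $D_\sigma$ at $z$ is
$V_1\otimes V_2$ in case (A), where the factors have dimensions
$p_\sigma$ and $q_\sigma$. In cases (C) and (D) it is $\Sym^2V$ and
$\bigwedge^2V$ with $\dim V=n$, and we put $V_1=V_2=V$. We denote the
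product in all three cases by a dot. The splitting $W=E\oplus E^\perp$
induces splittings $V_i=V_i'\oplus V_i''$, and the mixed products
$V_1'\cdot V_2''$ and $V_1''\cdot V_2'$ are conormal to
$D_E\times D_{E^\perp}$. In the same way $gT^\perp_\sigma$ determines
summands of $V_1$ and $V_2$, of dimension at least $3$. Choose unit
vectors $u_1,u_2$ in these summands, orthogonal to each other in cases
(C) and (D). Then $u_1\cdot V_2$ and $V_1\cdot u_2$ are conormal to
$g\fr t$.

Write $ku_i=a_i'+a_i''$ according to the splitting of $V_i$, and put
$$
 \psi(k)=ku_1\cdot a_2'-a_1'\cdot ku_2=a_1''\cdot a_2'-a_1'\cdot a_2''.
$$
The two expressions show that $\psi(k)$ is conormal to both spaces. After
exchanging $E$ and $E^\perp$ if necessary, $V_1'$ and $V_2''$ are
non-zero. There is then a $k$ with $ku_1\in V_1'$ and $ku_2\in V_2''$,
and for this $k$ we have $\psi(k)\ne0$. Since $\psi$ is real analytic and
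$K_z$ is connected, $\psi$ is non-zero on a dense set.
\end{proof}

\section{Intersections with the fibres of a product}
\label{sec:products}
Put $U=T^\perp$. We denote by $[C_T]\in H^*(X,\RR)$ the class dual to the
immersion $\{y\}\times X_T\subset X_U\times X_T\to X$. It does not depend
on the point $y\in X_U$. The next lemma is a case of the main argument of
\cite{v1}; we give the short proof.

\begin{lm}\label{hecke}
The class of $\eta_T$ is a linear combination of the classes
$[C_{\gamma T}]$ with $\gamma\in G(\QQ)$.
\end{lm}
\begin{proof}
Let $\calH$ be the space of harmonic forms on $D$ of the degree of
$\eta_T$ which are invariant under some arithmetic subgroup. The mean
value of the pointwise inner product makes it a pre-Hilbert space, on
which $G(\QQ)$ acts isometrically. Averaging over $\Gamma$ is the
orthogonal projection $\Pi$ onto the finite-dimensional subspace
$\calH^\Gamma\subset H^*(X,\RR)$.

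Let $\theta\in\calH^\Gamma$ represent $[C_T]$, and let $\theta_0$ be the
element of least norm in the closed convex hull of $G(\QQ)\theta$ in the
completion of $\calH$. It is fixed by $G(\QQ)$. In particular
$\theta_0=\Pi\theta_0$ is a smooth form, and by density it is
$G(\RR)$-invariant. The inner product with an invariant form is constant
on the convex hull. For invariant $\alpha$ we therefore get
$$
 \int_X\alpha\wedge\theta_0=\int_X\alpha\wedge\theta
 =\alpha(\fr t)\vol(X_T).
$$
By (\ref{pairing}), $\theta_0$ is a positive multiple of $\eta_T$. On the
other hand $\theta_0$ lies in the span of the forms $\Pi(\gamma\theta)$.
Each of these represents a multiple of a Hecke translate of $[C_T]$, and
is thus a combination of classes $[C_{\gamma'T}]$.
\end{proof}

We shall use Margulis' normal subgroup theorem \cite{ma}: a normal
subgroup of an arithmetic group in an almost $\QQ$-simple group of real
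rank at least two is finite or has finite index.

\begin{prop}\label{first}
Let $T$ be admissible and suppose that $\eta_T$ is not exact on
$\Lambda\backslash D$. Then $\Lambda$ contains a subgroup of finite index
of $\Gamma_{\gamma U}$ for some $\gamma\in G(\QQ)$.
\end{prop}
\begin{proof}
Rational homology is spanned by the classes of closed oriented manifolds
\cite{th}. Hence there is a closed connected oriented manifold $M$ and a
smooth map $f:M\to\Lambda\backslash D\to X$ with
$\int_Mf^*\eta_T\ne0$. By Lemma \ref{hecke} we may replace $T$ by a
translate, which is again admissible, and assume that $M$ has non-zero
intersection number with $C_T$.

After a homotopy $f$ is transversal to the immersion
$X_U\times X_T\to X$. The fibre product
$$
 Z=M\times_X(X_U\times X_T)
$$
is then a closed oriented manifold. Since $M$ has real dimension
$2(\dim D-\dim D_T)$, the real dimension of $Z$ is $2\dim D_U$. The fibre
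of $Z\to X_U$ over a regular value $y$ is the transversal intersection of
$M$ with $\{y\}\times X_T$. Thus the degree of $Z\to X_U$ is, up to sign,
the intersection number above. We choose a connected component $Z_0$ of
non-zero degree, and let $\Delta\subset\Gamma_U\times\Gamma_T$ be the
image of $\pi_1(Z_0)$. As $Z_0\to X$ factors through $M$, the group
$\Delta$ is conjugate in $\Gamma$ to a subgroup of $\Lambda$.

We draw two conclusions from the non-zero degree. First, the projection
$\Delta_1$ of $\Delta$ to $\Gamma_U$ has finite index, for otherwise
$Z_0\to X_U$ would factor through a non-compact covering. Second,
$Z_0\to X_U$ factors through the aspherical manifold
$\Delta\backslash(D_U\times D_T)$, so that
$$
 H_{2\dim D_U}(\Delta,\QQ)\ne0 .
$$
A subgroup of $\Gamma_T$ acts freely and properly on $D_T$, and so has no
homology above degree $2\dim D_T$. By (a) the projection
$\Delta\to\Gamma_T$ is therefore not injective.

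Its kernel $\Delta\cap\Gamma_U$ is a non-trivial torsion free normal
subgroup of $\Delta_1$. By (b) the normal subgroup theorem applies to
$G_U$, and hence $\Delta\cap\Gamma_U$ has finite index in $\Gamma_U$.
\end{proof}

\section{Orbits of real vectors}
\label{sec:orbits}
In this section and the next we fix a non-compact place $\sigma$ and
write $r=r_\sigma$. We regard $W$ as a subset of $W_\sigma$.

We begin with some linear algebra. Let $E_\sigma=R\oplus N$ be an
orthogonal decomposition into free modules, with $R$ of rank at least
$3$, and put $\fr s=\fr{su}(R)$. Then
\begin{equation}\label{decomp}
 \fr g_{E,\sigma}=\fr s\oplus\Hom_{B_\sigma}(R,N)\oplus\fr z ,
\end{equation}
where a homomorphism $\phi$ acts as $\phi-\phi^*$ and $\fr z$ is the
centralizer of $\fr s$. The algebra $\fr z$ preserves $R$ and $N$. If $N$
has rank $2$, then $\dim\fr z$ equals $4\delta^2$, $10$ or $6$ in the
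three cases, while $\dim\fr s$ is at least $9\delta^2-1$, $21$ or $15$.
So in that situation $\dim\fr z<\dim\fr s$.

\begin{lm}\label{subalg}
A subalgebra of $\fr g_{E,\sigma}$ containing $\fr s$ has the form
$\fr s\oplus\Hom(R,N_1)\oplus\fr z_1$, for a submodule $N_1\subset N$ and
a subspace $\fr z_1\subset\fr z$. If $N_1=N$, it is all of
$\fr g_{E,\sigma}$.
\end{lm}
\begin{proof}
As $\fr s$-modules the three summands in (\ref{decomp}) are adjoint, a
multiple of the standard module, and trivial. They have no constituent in
common, so the subalgebra is the sum of its intersections with them. The
standard module is irreducible over $\RR$ with commutant $\CC$, $\RR$ or
$\HH$ respectively. Hence $\fr s$ generates the associative algebra
$\End_{B_\sigma}(R)$, and an $\fr s$-stable subspace of $\Hom(R,N)$ is of
the form $\Hom(R,N_1)$. Finally, the subalgebra generated by $\fr s$ and
$\Hom(R,N)$ is normalized by $\fr z$. It is thus a non-zero ideal of the
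simple algebra $\fr g_{E,\sigma}$.
\end{proof}

We need Ratner's theorem \cite{ra} in the form given by Shah
\cite[Proposition 3.2]{sh}. Let $H$ be a semisimple $\QQ$-group with
$H(\RR)$ connected, $\Delta$ an arithmetic subgroup, and $S\subset H(\RR)$
a subgroup generated by unipotent one-parameter subgroups. Then the
closure of $\Delta S$ is $\Delta H'(\RR)^\circ$, where $H'$ is the
smallest $\QQ$-subgroup of $H$ with $S\subset H'(\RR)$.

\begin{prop}\label{dense}
Let $r(E)\ge3$ and let $\Delta$ be an arithmetic subgroup of $G_E$. Let
$y\in E_\RR$ be such that $y_\sigma B_\sigma\cap E=0$. Then the closure
of $\Delta y$ contains $G_E(\RR)y$.
\end{prop}
\begin{proof}
The free submodules $N\subset E_\sigma$ of rank $2$ containing $y_\sigma$
form a Grassmannian, in which the non-degenerate ones are a non-empty
open set. For each non-zero $w\in E$, those containing $w$ form a closed
nowhere dense set. By Baire's theorem we can choose $N$ non-degenerate
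with $N\cap E=0$. Its orthogonal complement $R$ in $E_\sigma$ has rank at
least $4$ and positive Witt index. Hence $S=\SU(R)$ is a non-compact
connected simple Lie group, and so is generated by unipotent
one-parameter subgroups. It fixes $y$. By Ratner's theorem it suffices to
prove that the smallest $\QQ$-subgroup $H'\subset G_E$ containing $S$ is
$G_E$.

The group $H'$ is reductive, because $G_E(\QQ)$ has no unipotent
elements. Its Lie algebra $\fr h$ is a $\QQ$-subalgebra of $\fr g_E$. The
$F$-subspace $\fr h_0=\bigcap_{a\in F^\times}a\fr h$ is an ideal of
$\fr h$, and hence a reductive Lie algebra over $F$. Since $a$ acts on
$\fr s$ by the scalar $\sigma(a)$, we have
$\fr s\subset\fr h_{0,\sigma}$. Let $\fr m$ be the sum of those
$F$-simple ideals of $\fr h_0$ to which $\fr s$ projects non-trivially.
Then $\fr s\subset\fr m_\sigma$. Now $\fr s$ is absolutely simple, and
the absolutely simple factors of an $F$-simple algebra all have the same
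dimension. Therefore every simple ideal of $\fr m_\sigma$ has dimension
at least $\dim\fr s>\dim\fr z$.

Write $\fr m_\sigma=\fr s\oplus\Hom(R,N_1)\oplus\fr z_1$ as in Lemma
\ref{subalg}. The first two summands generate a subalgebra which is an
ideal of codimension at most $\dim\fr z$. By the previous paragraph they
generate $\fr m_\sigma$. Consequently the set of vectors in $E_\sigma$
killed by $\fr m_\sigma$ is $N\cap N_1^\perp$. As $\fr m$ is defined over
$F$, this set is spanned by vectors of $E$, and so it is zero by the
choice of $N$. Thus $N_1=N$, and Lemma \ref{subalg} gives
$\fr m=\fr g_E$.
\end{proof}

\section{Groups containing a smaller arithmetic group}
\label{sec:generation}
Let $\Lambda\subset\Gamma$ be a subgroup. We call a subspace $E$
{\it full} if $\Lambda\cap\Gamma_E$ has finite index in $\Gamma_E$.
Subspaces and $\Lambda$-translates of full subspaces are full. We first
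treat full hyperplanes, under the assumption
$$
 \text{$U$ is full, $\dim U=n-1$, $r(U)\ge3$, and $\Lambda$ does not
 preserve $U$.}\eqno(*)
$$

\begin{lm}\label{shrink}
Assume $(*)$. If $x\in W_\RR$ satisfies $h(x,x)=0$, then $0$ lies in the
closure of $\Lambda x$.
\end{lm}
\begin{proof}
Let $\mathcal L$ be the $\Lambda$-orbit of the line $\ell_0=U^\perp$. For
$\ell\in\mathcal L$ put $H_\ell=G_{\ell^\perp}(\RR)$. By $(*)$ there is
a line $\ell'\ne\ell_0$ in $\mathcal L$. The span of its
$(\Lambda\cap\Gamma_U)$-orbit is preserved by $G_U$, and so contains $U$
by (\ref{irred}). In particular no plane contains all the lines of
$\mathcal L$.

We next show that the groups $H_\ell$ generate $G(\RR)$. Let $\fr a$ be
the Lie algebra generated by $\fr g_U$ and $\fr g_{\ell'^\perp}$, and
apply Lemma \ref{subalg} to $\fr a_\sigma$ with $R=U_\sigma$ and
$N=\ell_{0,\sigma}$. By (\ref{irred}) the algebra $\fr a$ does not
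preserve $\ell_0$, so $N_1\ne0$. Since (\ref{decomp}) is now defined over
$F$, the algebra $\fr a$ contains a non-zero $B$-linear map
$U\to\ell_0$. Such a map is onto, whence $N_1=N$ and $\fr a=\fr g_W$. As
$G(\RR)$ is connected, the assertion follows.

For $z\in W_\RR$ let $P(z)$ be the smallest subspace with
$z_\sigma\in P(z)_\sigma$. We claim that for $h(z,z)=0$ and
$\ell\in\mathcal L$
\begin{equation}\label{step}
 H_\ell\, z\subset\overline{\Lambda z}\qquad\text{if}\qquad
 \dim P(z)\ge3\ \ \text{or}\ \ \ell\not\subset P(z).
\end{equation}
Let $y$ be the orthogonal projection of $z$ to $\ell^\perp_\RR$. The
group $H_\ell$ fixes $z-y$, so the claim follows from Proposition
\ref{dense} unless $y_\sigma B_\sigma$ contains a non-zero
$w\in\ell^\perp$. In that case $y_\sigma B_\sigma=wB_\sigma$ for
dimension reasons, and hence $P(z)\subset\ell+wB$. By the hypothesis in
(\ref{step}), $P(z)$ must then be a line. Since $z_\sigma B_\sigma$ maps
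onto $wB_\sigma$, it is all of $P(z)_\sigma$. But $z_\sigma B_\sigma$ is
totally isotropic and $P(z)$ is anisotropic. This contradiction proves
(\ref{step}).

Now let $\ell_1,\ell_2,\ldots$ be lines in $\mathcal L$, where we require
$\ell_1\not\subset P(x)$ if $\dim P(x)\le2$. We show by induction that
$$
 O_j=H_{\ell_j}\cdots H_{\ell_1}x\subset\overline{\Lambda x}.
$$
For $j=1$ this is (\ref{step}). To pass from $j$ to $j+1$ it is enough
that (\ref{step}) applies, with $\ell=\ell_{j+1}$, to a dense set of
$z\in O_j$. If $x_\sigma=0$, then $P(z)=0$ and it applies to all of them.

Suppose that $x_\sigma\ne0$. For no plane $P$ do the $\sigma$-components
of $O_1$ all lie in $P_\sigma$. This is clear if $\dim P(x)\ge3$.
Otherwise $x_\sigma\notin\ell_{1,\sigma}$, so that by irreducibility
these components span a module containing $\ell_{1,\sigma}^\perp$. For
each $P$ the condition $(h_j\cdots h_1x)_\sigma\in P_\sigma$ thus defines
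a proper real analytic subset of the connected manifold
$H_{\ell_j}\times\cdots\times H_{\ell_1}$. There are countably many
planes, so $\dim P(z)\ge3$ on a dense subset of $O_j$. This completes the
induction.

It follows that $G(\RR)x\subset\overline{\Lambda x}$. The submodule
$I=xB_\RR$ is totally isotropic. Choose a totally isotropic submodule
$I'$ dual to it, and define $g_t\in G(\RR)$ by
\begin{equation}\label{gt}
 g_t=e^{-t}\ \text{on } I,\qquad g_t=e^{t}\ \text{on } I',\qquad
 g_t=1\ \text{on }(I\oplus I')^\perp .
\end{equation}
Then $g_tx\to0$ as $t\to\infty$.
\end{proof}

We now use the classical fact that a discrete group is cocompact once its
orbits enter every horoball; compare \cite{bg}.

\begin{prop}\label{hyperplane}
Assume $(*)$. Then $\Lambda$ has finite index in $\Gamma$.
\end{prop}
\begin{proof}
Choose a euclidean norm on $W_\RR$ for which $G(\RR)$ is closed under
transposition and $K$ is its orthogonal part. This embeds $D$ as a
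totally geodesic submanifold of the space of euclidean norms, and in this
proof we use the induced metric. Suppose that the index is infinite. Then
$\Lambda\backslash D$ is complete and not compact, so it contains a
minimizing ray starting at the image of $o$. Its lift is $\exp(tA)o$,
where $A\ne0$ is a symmetric element of the Lie algebra of $G(\RR)$. Let
$b$ be the Busemann function of this ray, with $b(o)=0$. Since the ray is
minimizing,
\begin{equation}\label{bounded}
 b(\lambda^{-1}o)\ge0\qquad\text{for all }\lambda\in\Lambda .
\end{equation}

Let $a_1>\cdots>a_s$ be the positive eigenvalues of $A$, and let $I_j$ be
the sum of the eigenspaces for $a_1,\ldots,a_j$. As $A$ is
$B_\RR$-linear and skew for $h$, the $I_j$ are totally isotropic
submodules, and the flag defined by all the eigenvalues consists of the
$I_j$ and the $I_j^\perp$. Write $J(g,I)$ for the factor by which $g$
multiplies the euclidean volume on $I$. For $g\in G(\RR)$ we have
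$J(g,I_j^\perp)=J(g,I_j)$. Indeed, modulo $K$ we may assume that $g$
preserves $I_j$, and then it preserves a non-degenerate form on
$I_j^\perp/I_j$. The usual formula for Busemann functions on the space of
norms \cite[Chapter II.10]{bh} therefore reads
\begin{equation}\label{busemann}
 b(g^{-1}o)=\sum_{j=1}^s\kappa_j\log J(g,I_j)
 \qquad\text{with constants }\kappa_j>0 .
\end{equation}

Suppose first that $I=I_s\cap U_\RR$ is non-zero. Choose $I'\subset U_\RR$
and define $g_t\in G_U(\RR)$ by (\ref{gt}). As $t\to\infty$ the maps
$g_t$ remain bounded on $I^\perp\supset I_s$ and contract $I$. So all
$J(g_t,I_j)$ are bounded above and $J(g_t,I_s)\to0$. Since
$\Lambda\cap\Gamma_U$ is cocompact in $G_U(\RR)$, there are bounded
elements $c_t$ with $\lambda_t=c_tg_t\in\Lambda$. By (\ref{busemann}) we
get $b(\lambda_t^{-1}o)\to-\infty$, contradicting (\ref{bounded}).

Suppose now that $I_s\cap U_\RR=0$. Then $I_s$ embeds into
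$W_\RR/U_\RR\cong B_\RR$. As $B_\RR$ is semisimple, $I_s=xB_\RR$ for some
$x$, and $h(x,x)=0$. Lemma \ref{shrink} gives $\lambda_k\in\Lambda$ with
$\lambda_kx\to0$. The restrictions of the $\lambda_k$ to $I_s$ then tend
to zero, and (\ref{busemann}) again contradicts (\ref{bounded}).
\end{proof}

\begin{thm}\label{generation}
Suppose that there is a full subspace $U$ with $r(U)\ge3$. Then either
$\Lambda$ has finite index in $\Gamma$, or a subgroup of finite index of
$\Lambda$ preserves a subspace other than $0$ and $W$.
\end{thm}
\begin{proof}
Enlarging $U$, we may assume that it is maximal among full subspaces. If
$U=W$ we are done, so assume that $U\ne W$.

We first show that every $\mu\in\Lambda$ which fixes a subspace of
codimension $2$ pointwise preserves $U$. The subspace $E=U\cap\mu U$ has
codimension at most $2$ in $U$, so that $r(E)\ge1$ and $\dim E\ge4$.
Suppose that $\mu U\ne U$ and choose $w\in\mu U\setminus U$. Put
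$$
 E'=E+wB,\qquad W'=U+wB .
$$
The subspace $E'$ is full, as it lies in $\mu U$. Hence
$\Lambda\cap\Gamma_{E'}$ is Zariski dense in $G_{E'}$ and does not
preserve $E=U\cap E'$. It follows that $\Lambda\cap\Gamma_{W'}$ does not
preserve $U$. Proposition \ref{hyperplane}, applied to the space $W'$ and
this group, shows that $W'$ is full. This contradicts the maximality of
$U$.

Now let $U'=\lambda U$ with $\lambda\in\Lambda$. Since $U'$ is dense in
$U'_\sigma$, it contains planes $P$ with $r(P)=1$. For such a plane
$G_P(\RR)$ is not compact, so $\Gamma_P$ is infinite. Let $G_P^+\ne1$ be
the identity component of its Zariski closure; it depends only on the
commensurability class of $\Gamma_P$. The plane $P$ is full, so by the
first step $G_P^+$ preserves $U$. The groups $G_P^+$ are permuted by
$G_{U'}(\QQ)$, and therefore generate the almost $\QQ$-simple group
$G_{U'}$. Thus $G_{U'}$ preserves $U$, and (\ref{irred}) gives $U'=U$ or
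$U'\perp U$.

The $\Lambda$-orbit of $U$ therefore consists of mutually orthogonal
subspaces. It is finite, and the stabilizer of $U$ has finite index in
$\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\Lambda$ has finite index, the class of $\eta_T$ is non-zero by
(\ref{positive}). Conversely, suppose that it is non-zero. Proposition
\ref{first} provides a full subspace of Witt index at least $3$ at the
place given by (b). So Theorem \ref{generation} applies, and its second
alternative is excluded by Lemma \ref{reducible}.
\end{proof}

\section{Intersection numbers on subvarieties}
\label{sec:subvarieties}
Fix an admissible $T$ with $\dim D_T=c(X)$, and let $c\le c(X)$. Let
$f:M\to X$ be a map from a closed connected oriented manifold of real
dimension $2(\dim X-c)$. It lifts to the covering defined by
$f_*\pi_1(M)$. By Theorem \ref{main} this group has finite index as soon
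as
\begin{equation}\label{criterion}
 \langle\eta_T\,L^{c(X)-c}\rangle_M\ne0 .
\end{equation}
Under the hypothesis of Corollary \ref{homlef} this number is a non-zero
multiple of (\ref{positive}), which proves the corollary.

For subvarieties we use the following case of the Ax--Schanuel theorem of
Mok, Pila and Tsimerman \cite[Theorem 1.1]{mpt}. Let $u:D\to X$ be the
uniformization, $V\subset X$ a subvariety, and $Y\subset D$ the
intersection of $D$ with an algebraic subvariety of $\check D$. If an
irreducible component of $Y\cap u^{-1}(V)$ has dimension greater than
$\dim Y+\dim V-\dim X$, then its image lies in a proper weakly special
subvariety of $X$.

\begin{prop}\label{generic}
If $V\subset X$ is irreducible and Hodge generic of codimension
$c\le c(X)$, then $\langle\eta_T\,L^{c(X)-c}\rangle_V>0$.
\end{prop}
\begin{proof}
By (\ref{defeta}) the integrand is non-negative on $V$. It is positive at
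a smooth point $z=go$ of $\tilde V=u^{-1}(V)$ if the tangent space of
$\tilde V$ at $z$ is transversal to $gk\fr t$ for some $k\in K$. We have
to find one such point.

Regard $D$ as a domain in $\fr p$ by the Harish-Chandra embedding, and
consider the linear projection $\pi:\fr p\to\fr p/\fr t$. Suppose that
$\pi$ is nowhere submersive on the smooth part of $\tilde V$. On a
non-empty open set where its rank is constant, the fibres then have
dimension greater than $\dim D_T-c\ge0$. We apply the Ax--Schanuel
theorem to the affine subspaces parallel to $\fr t$. It follows that an
open subset of $V$ is covered by proper weakly special subvarieties of
positive dimension.

A weakly special subvariety is a fibre of a special subvariety with
respect to a decomposition of its adjoint group over $\QQ$. Since
$G^{\op{ad}}$ is $\QQ$-simple, the only such fibres of $X$ itself are $X$
and points. Hence our open subset of $V$ is covered by proper special
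subvarieties. There are countably many of these, so one of them contains
$V$, contrary to the assumption.

Thus at some smooth point $z=go$ the tangent space of $\tilde V$ is
transversal to $\fr t$. In the Harish-Chandra coordinates the derivative
of $g$ at $o$ is given by an element of the complexification $K_\CC$. The
tangent space is therefore transversal to $gk\fr t$ for some
$k\in K_\CC$. This is a Zariski open condition on $k$, and $K$ is Zariski
dense in $K_\CC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
Let $M\to V$ be a resolution of singularities. By Proposition
\ref{generic} and (\ref{criterion}) the image of $\pi_1(M)$ has finite
index in $\Gamma$. Choose a Zariski open subset $V^\circ\subset V$ over
which $M\to V$ is an isomorphism and $S\to V$ is a topological fibration.
The fibres have finitely many components, so the fundamental group of the
preimage of $V^\circ$ in $S$ maps onto a subgroup of finite index of
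$\pi_1(V^\circ)$. The latter group surjects onto $\pi_1(M)$, and the
first assertion follows. The second holds because the irreducible
components of $\tilde V$ correspond to the cosets of the image of
$\pi_1(V^\circ)$.
\end{proof}

\section{Numerical examples}
\label{sec:examples}
We now estimate $c(X)$. In cases (C) and (D) a subspace of dimension $t$
contributes $t(t+1)/2$, respectively $t(t-1)/2$, to $\dim D_T$ at each
non-compact place. In case (A) it contributes $a_\sigma b_\sigma$, where
$(a_\sigma,b_\sigma)$ is its signature. Since $W$ is dense in $W_\RR$,
any signatures with $a_\sigma\le p_\sigma$, $b_\sigma\le q_\sigma$ and
$a_\sigma+b_\sigma=t\delta$ can be realized.

For $\delta=1$ and a single non-compact factor $\SU(p,q)$, admissibility
thus means
$$
 \frac ap+\frac bq<1,\qquad a\le p-3,\qquad b\le q-3,
$$
and this gives (\ref{model}).

In general let $e$ be the number of non-compact places, and put
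$\delta=1$ in cases (C) and (D). Suppose that $r_\sigma(W)\ge6$ for some
$\sigma$, and take $t=\lfloor(n-1)/2\rfloor$. In case (A) we can choose
$a_\sigma\le p_\sigma/2$ and $b_\sigma\le q_\sigma/2$, and the two
differences then add up to at most $\delta$. The resulting $T$ is
admissible, and we obtain
$$
 c(X)\ge\tfrac14\dim X-e\,\delta^2n .
$$

The table lists some admissible choices for $e=\delta=1$. The last column
is the dimension from which on every Hodge generic subvariety has
arithmetic monodromy.
$$
 \begin{array}{|c|c|c|c|c|}
 \hline
 \text{real group}&\dim X&T&\dim D_T&\dim V\ge\\ \hline
 \SU(6,6)&36&(2,3)&6&30\\
 \SU(10,10)&100&(4,5)&20&80\\
 \SU(7,15)&105&(3,8)&24&81\\
 \SU(20,20)&400&(9,10)&90&310\\
 \Sp(22,\RR)&66&t=5&15&51\\
 \Sp(42,\RR)&231&t=10&55&176\\
 \SO^*(42)&210&t=10&45&165\\
 \hline
 \end{array}
$$

\section{Further comments}
\label{sec:comments}
The genericity assumption in Theorem \ref{mono} cannot be dropped. In the
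situation of (\ref{model}) with $\delta=1$ there are special subvarieties
of type $\SU(p-1,q)$, which have codimension $q$ and monodromy of
infinite index. They also show that $\eta_T$ cannot be replaced in
Theorem \ref{main} by the power of $L$ of the same degree. Some condition
on the rank is needed as well. There are compact ball quotients which
fibre over curves of higher genus, see \cite{de}, and the fibres are
divisors whose monodromy has infinite index.

Condition (a) enters the proof at a single point, namely in Proposition
\ref{first}, to show that $\Lambda\cap\Gamma_U$ is non-trivial. Without
it we still find a translate $U$ of $T^\perp$ such that
$\Lambda\cap(\Gamma_U\times\Gamma_{U^\perp})$ projects onto a subgroup of
finite index of $\Gamma_U$. The rest of the argument goes through as soon
as $\Lambda$ contains one non-trivial element of this $\Gamma_U$. An
affirmative answer to Question \ref{question} would allow $\dim T^\perp=6$,
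and would give arithmetic monodromy for Hodge generic subvarieties whose
dimension is only linear in $n$.

Finally, we have used the compactness of $X$ both in the intersection
theory and in the orbit closure argument. The results say nothing about
the boundary intersection numbers of \cite{egh}, and the proof gives no
bound for the index of the monodromy group.

\begin{thebibliography}{99}
\bibitem{ac} N.~A'Campo, {\it Tresses, monodromie et le groupe
symplectique.} Comment. Math. Helv. {\bf 54} (1979), 318--327.
\bibitem{be} A.~Beauville, {\it Le groupe de monodromie des familles
universelles d'hypersurfaces et d'intersections compl\`etes.} Lecture
Notes in Math. {\bf 1194}, Springer, 1986, 8--18.
\bibitem{bg} R.~Bieri, R.~Geoghegan, {\it Connectivity properties of
group actions on non-positively curved spaces.} Mem. Amer. Math. Soc.
{\bf 161} (2003).
\bibitem{bt} C.~Brav, H.~Thomas, {\it Thin monodromy in $\Sp(4)$.}
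Compos. Math. {\bf 150} (2014), 333--343.
\bibitem{bh} M.~Bridson, A.~Haefliger, {\it Metric spaces of non-positive
curvature.} Springer, 1999.
\bibitem{cv} I.~Chatterji, T.~N.~Venkataramana, {\it Discrete linear
groups containing arithmetic groups.} Preprint, 2009.
\bibitem{cmw} C.~Connell, D.~B.~McReynolds, S.~Wang, {\it The natural
flow and the critical exponent.} Preprint, 2023.
\bibitem{dgk} J.~Danciger, F.~Gu\'eritaud, F.~Kassel, {\it Combination
theorems in convex projective geometry.} Preprint, 2024.
\bibitem{dm} P.~Deligne, G.~D.~Mostow, {\it Monodromy of hypergeometric
functions and non-lattice integral monodromy.} Publ. Math. IH\'ES
{\bf 63} (1986), 5--89.
\bibitem{de} M.~Deraux, {\it Forgetful maps between Deligne--Mostow ball
quotients.} Geom. Dedicata {\bf 150} (2011), 377--389.
\bibitem{egh} C.~Erdenberger, S.~Grushevsky, K.~Hulek, {\it Some
intersection numbers of divisors on toroidal compactifications of
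$\calA_g$.} J. Algebraic Geom. {\bf 19} (2010), 99--132.
\bibitem{es} S.~Eterovi\'c, T.~Scanlon, {\it Likely intersections.}
Preprint, 2022.
\bibitem{gs} P.~Griffiths, W.~Schmid, {\it Recent developments in Hodge
theory: a discussion of techniques and results.} Discrete subgroups of
Lie groups and applications to moduli (Bombay, 1973), Oxford Univ. Press,
1975, 31--127.
\bibitem{gmst} S.~Grushevsky, G.~Mondello, R.~Salvati Manni,
J.~Tsimerman, {\it Compact subvarieties of the moduli space of complex
abelian varieties.} Preprint, 2024.
\bibitem{ku} N.~Khelifa, D.~Urbanik, {\it Existence and density of
typical Hodge loci.} Preprint, 2023.
\bibitem{ma} G.~A.~Margulis, {\it Discrete subgroups of semisimple Lie
groups.} Springer, 1991.
\bibitem{mpt} N.~Mok, J.~Pila, J.~Tsimerman, {\it Ax--Schanuel for
Shimura varieties.} Ann. of Math. {\bf 189} (2019), 945--978.
\bibitem{nr} T.~Napier, M.~Ramachandran, {\it The $L^2$
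$\bar\partial$-method, weak Lefschetz theorems, and the topology of
K\"ahler manifolds.} J. Amer. Math. Soc. {\bf 11} (1998), 375--396.
\bibitem{no1} M.~V.~Nori, {\it Zariski's conjecture and related
problems.} Ann. Sci. \'Ecole Norm. Sup. {\bf 16} (1983), 305--344.
\bibitem{no2} M.~V.~Nori, {\it A nonarithmetic monodromy group.} C. R.
Acad. Sci. Paris S\'er. I Math. {\bf 302} (1986), 71--72.
\bibitem{pr} V.~Platonov, A.~Rapinchuk, {\it Algebraic groups and number
theory.} Academic Press, 1994.
\bibitem{ra} M.~Ratner, {\it Raghunathan's topological conjecture and
distributions of unipotent flows.} Duke Math. J. {\bf 63} (1991),
235--280.
\bibitem{sa} P.~Sarnak, {\it Notes on thin matrix groups.} Thin groups
and superstrong approximation, MSRI Publ. {\bf 61}, 2014, 343--362.
\bibitem{sh} N.~Shah, {\it Uniformly distributed orbits of certain flows
on homogeneous spaces.} Math. Ann. {\bf 289} (1991), 315--334.
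\bibitem{th} R.~Thom, {\it Quelques propri\'et\'es globales des
vari\'et\'es diff\'erentiables.} Comment. Math. Helv. {\bf 28} (1954),
17--86.
\bibitem{v1} T.~N.~Venkataramana, {\it Cohomology of compact locally
symmetric spaces.} Compos. Math. {\bf 125} (2001), 221--253.
\bibitem{v2} T.~N.~Venkataramana, {\it Image of the Burau representation
at $d$-th roots of unity.} Ann. of Math. {\bf 179} (2014), 1041--1083.
\end{thebibliography}
\end{document}
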